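\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\mes}{\operatorname{mes}}

\title[Eigenfunction localization in all dimensions]{Eigenfunction localization for periodic Schr\"odinger operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=-\Delta+V$ on the square torus $\T^d$. In every dimension and for almost every trigonometric polynomial $V$, we show that the Fourier series of each eigenfunction decays exponentially away from a bounded number of frequencies, uniformly in the energy. In particular the eigenfunctions are uniformly bounded. For $d=2$, where Wang obtained this under a genericity condition, we prove it for \emph{every} nonconstant trigonometric polynomial. For smooth potentials on $\T^2$, uniform boundedness holds on a prevalent set and fails on a residual set.
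\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the theorems}

Let $\T^d=\R^d/2\pi\Z^d$ carry its probability measure, let $V$ be real, and let
\begin{equation}
H=-\Delta+V\qquad\text{on }L^2(\T^d).
\end{equation}
Eigenfunctions are normalized in $L^2$. A trigonometric polynomial has degree at most $k$ if its frequencies lie in $[-k,k]^d$. The mean of $V$ only shifts the spectrum, and we take it to be zero when convenient.

Call $V$ \emph{localizing} if for every $\gamma>0$ there is $M=M(V,\gamma)$ with the following property. Each eigenvalue $E$ has multiplicity at most $M$, and there is a set $Z_E$ of at most $M$ points $\xi\in\Z^d$, all with $||\xi|^2-E|\le M$, such that every eigenfunction $\phi$ with eigenvalue $E$ obeys
\begin{equation}\label{loc}
|\hat\phi(j)|\le\max_{\xi\in Z_E}e^{-\gamma|j-\xi|},\qquad j\in\Z^d.
\end{equation}
Summing over $j$ gives, with $C$ independent of $E$,
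\begin{equation}\label{bdd}
\|\phi\|_{L^\infty}\le\|\hat\phi\|_{\ell^1}\le C.
\end{equation}

Wang \cite{W} treated $d=2$ and polynomials of degree $k$ subject to explicit algebraic genericity conditions. The conclusion there is \eqref{loc} with $\gamma=1$, up to a constant factor, together with the multiplicity bound $Ck^4$. Higher dimensions were left as a direction for further work. Our first theorem covers all dimensions and all sets of frequencies.

\begin{theorem}\label{T1}
Let $q_1,\dots,q_m\in\Z^d\setminus\{0\}$, with $q_i\ne\pm q_j$ for $i\neq j$, let $\theta_1,\dots,\theta_m\in\R$, and put
\[
V_t(x)=\sum_{i=1}^m2t_i\cos(q_i\cdot x+\theta_i),\qquad t\in\R^m.
\]
If $\dim\spn\{q_i\}\ge d-1$, then $V_t$ is localizing for almost every $t$. Otherwise, for every $t$, the multiplicities and the $L^\infty$ norms of the eigenfunctions are unbounded.
\end{theorem}

No smallness of $t$ is assumed.

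\begin{corollary}
For all $d,k\ge1$, almost every real trigonometric polynomial of degree at most $k$ on $\T^d$ is localizing, satisfies \eqref{bdd}, and gives simple spectrum.
\end{corollary}

In two dimensions no genericity is needed.

\begin{theorem}\label{T2}
Every nonconstant real trigonometric polynomial on $\T^2$ is localizing. If its degree is at most $k$, all but finitely many eigenvalues have multiplicity at most $144k^2$.
\end{theorem}

Constant potentials must be excluded, since their multiplicities are unbounded. Beyond polynomials, the answer depends on the meaning of ``generic''.

\begin{theorem}\label{T3}
{\rm(a)} Let $V_0\in C^\infty(\T^2)$ be real. For almost every $(t_1,t_2)\in\R^2$, the potential $V_0+2t_1\cos x_1+2t_2\cos x_2$ satisfies \eqref{bdd}.

{\rm(b)} Let $\mathcal X$ be a Fr\'echet space, continuously embedded in $C(\T^2;\R)$, which contains the real trigonometric polynomials as a dense subspace. For a residual set of $V\in\mathcal X$, no orthonormal basis of eigenfunctions is bounded in $L^\infty$.
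\end{theorem}

By (a), the bound \eqref{bdd} is prevalent in $C^\infty(\T^2)$ in the sense of \cite{HSY}. In (b) one may take $C^\infty$, or the space $\sum w(q)|\hat V(q)|<\infty$ for any weight $w\ge1$. So no decay condition on $\hat V$, however strong, can replace the polynomial hypothesis in Theorem \ref{T2}.

\medskip
\noindent\emph{Motivation and earlier work.}
If $\phi_1,\dots,\phi_\mu$ is an orthonormal basis of an eigenspace, the largest value at $x$ of an eigenfunction in that space is $(\sum|\phi_j(x)|^2)^{1/2}$. This is at least $\sqrt\mu$ at some point, so \eqref{bdd} forces bounded multiplicity and fails for $V=0$, $d\ge2$. Toth and Zelditch \cite[\S4.4]{TZ} asked what a potential does to the large eigenfunctions of the square torus, in any dimension. They noted that such eigenfunctions might survive even after all eigenvalues have become simple. The Corollary rules this out for almost all polynomials. Theorem \ref{T3}(b), with the generic simplicity of the spectrum \cite{Uh}, shows that it does happen for smooth potentials.

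The closest result is \cite{W}. On $\T^2$, Zygmund's uniform $L^4$ bound \cite{Zy} was extended to $V\in L^2$ in \cite{BBZ}, and quantitative equidistribution is studied in \cite{Ue}. In general dimension there is a large literature on eigenvalue asymptotics, for example \cite{ERT,FKT1,FKT2,Fr,PS,BLM}. From it we take the principle that near a resonance $H$ reduces to a Schr\"odinger operator in fewer variables. We know of no earlier proof of \eqref{loc} or \eqref{bdd} for almost all polynomials on the square torus with $d\ge3$.

\medskip
\noindent\emph{Method of the proof and genericity.}
We reduce \eqref{loc} to counting certain lattice points, called peaks (sect.~2). The count is made by induction on the dimension, for all energies in an arithmetic progression at once. Near a peak, the frequencies of $V$ which are almost orthogonal to it span a proper subspace. We freeze their amplitudes. The peak then produces a bounded cluster of eigenvalues, holomorphic in the other amplitudes on a very large ball (sect.~3). When only one of those amplitudes is nonzero, few clusters can share an eigenvalue. A Cartan type estimate transfers this to almost all amplitudes (sects.~4, 5). Eliminating resonances through resultants and Cartan's estimate is familiar from quasi-periodic localization, cf.\ \cite{GS}.

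For Theorem \ref{T2} we follow \cite{W} in studying the eigenvalue correction as a function of the angle. The new point is that its leading part is quadratic in $V$ and always strictly convex between its poles (sect.~6). Theorem \ref{T3} is proved in sect.~7.

The constants in Theorem \ref{T1} come from a compactness argument and are not effective. We do not know whether ``almost every $t$'' can be replaced by ``every $t$ with nonzero entries'' when $d\ge3$, and we do not treat smooth potentials in those dimensions.

\section{Peaks and separation on the annuli}

The induction needs a slightly wider setting. Let $\Gamma$ be a lattice of full rank in a Euclidean space, with all inner products rational. Let $Q=\{\pm q_1,\dots,\pm q_m\}\subset\Gamma\setminus\{0\}$, $v_{\pm q_j}=t_je^{\pm i\theta_j}$, and
\begin{equation}
Hu(\eta)=|\eta|^2u(\eta)+\sum_{q\in Q}v_qu(\eta-q),\qquad\eta\in\Gamma.
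\end{equation}
For $\Gamma=\Z^d$ this is $-\Delta+V_t$ acting on Fourier coefficients. Write $H_\Omega$ for the compression of $H$ to $\ell^2(\Omega)$. Let $b\geq 1$ be an upper bound for the lengths $|q|$, and put $C_\gamma=1+\sum|v_q|e^{\gamma|q|}$. Unmarked norms are $\ell^2$ norms or operator norms.

Define $Z(\gamma,E,\delta)$ to be the set of $\xi\in\Gamma$ for which there is $u:\Gamma\to\C$ with
\begin{equation}\label{peak}
u(\xi)=1,\qquad|u(\eta)|\le e^{\gamma|\eta-\xi|},\qquad|(H-E)u(\eta)|\le\delta e^{\gamma|\eta-\xi|}\quad(\eta\in\Gamma).
\end{equation}
We call $\xi$ a \emph{peak} and $u$ its \emph{witness}. The set increases with $\gamma$ and $\delta$. Taking $\eta=\xi$ gives
\begin{equation}\label{shell}
||\xi|^2-E|\le C_\gamma\qquad\text{if }\xi\in Z(\gamma,E,\delta),\ \delta\le1.
\end{equation}

\begin{lemma}\label{Lpeak}
Let $\Gamma=\Z^d$. If $\sup_E\#Z(\gamma,E,0)<\infty$ for every integer $\gamma\ge1$, then $V_t$ is localizing.
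\end{lemma}

\begin{proof}
Let $Hu=Eu$, $\|u\|=1$ and $u(\eta)\ne0$. Choose $z$ maximizing $|u(z)|e^{-\gamma|z-\eta|}$. By the triangle inequality $|u(\eta')|\le|u(z)|e^{\gamma|\eta'-z|}$ for all $\eta'$, so $z\in Z(\gamma,E,0)$. Also $|u(\eta)|\le|u(z)|e^{-\gamma|z-\eta|}$. This proves \eqref{loc}. It also shows that no eigenfunction vanishes on all of $Z(\gamma,E,0)$, which bounds the multiplicity.
\end{proof}

The same argument, applied to a unit eigenvector $u$ of $H_\Omega$ with eigenvalue $\mu$, gives
\begin{equation}\label{agmon}
|u(\eta)|\le\exp\bigl(-\dist(\eta,\{z\in\Omega:||z|^2-\mu|\le C_1\})\bigr).
\end{equation}

A \emph{$Q$-subspace} is a subspace $U$ spanned by a subset of $Q$, possibly empty. Let $\pi=\pi_U$ and $\pi^\perp$ be the orthogonal projections onto $U$ and $U^\perp$. By rationality, $\Gamma^U=\pi\Gamma$ and $\pi^\perp\Gamma$ are lattices with rational inner products. Let $H^U$ be the operator on $\Gamma^U$ built from $Q\cap U$ with the same coefficients, and let $Z^U$ denote its sets of peaks.

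\begin{lemma}\label{Lred}
Let $z\in\Gamma$, $L\ge1$, $\delta\le1$ and $\rho(\eta)=e^{\gamma|\eta-z|}L^{|\pi^\perp(\eta-z)|}$. Suppose that $u(z)=1$, $|u|\le\rho$ and $|(H-E)u|\le\delta\rho$. Let $X=\min_{q\in Q\setminus U}|z\cdot q|>0$, with $X=\infty$ if $Q\subset U$. Then
\[
\pi z\in Z^U\bigl(\gamma+1,\ E-|\pi^\perp z|^2,\ \delta+CL^{2b}(1+|\pi z|)/X\bigr),
\]
where $C=C(H,\gamma)$. A witness is the restriction of $u$ to $z+U$, moved to $\Gamma^U$ by $\pi$ and extended by zero.
\end{lemma}

\begin{proof}
The equation gives $||\eta|^2-E|\,|u(\eta)|\le CL^b\rho(\eta)$. In particular $||z|^2-E|\le CL^b$, and so $||\eta|^2-|z|^2|\,|u(\eta)|\le CL^b\rho(\eta)$. Take $\eta=z+\ell-q$ with $\ell\in\Gamma\cap U$ and $q\in Q\setminus U$. Then
\[
|\eta|^2-|z|^2=-2z\cdot q+2(\pi z)\cdot\ell+|\ell-q|^2,\qquad\rho(\eta)\le CL^be^{\gamma|\ell|}.
\]
Hence $X|u(\eta)|\le CL^{2b}(1+|\pi z|)e^{(\gamma+1)|\ell|}$. The terms $v_qu(\eta)$ of this form are exactly the ones dropped in passing from $H$ to $H^U+|\pi^\perp z|^2$.
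\end{proof}

\noindent\emph{Convention on sequences.}
Several arguments concern sequences, whose index $n$ we suppress. To avoid repeated extraction of subsequences we choose a free ultrafilter on $\mathbb N$. Limits are taken along it. An assertion about sequences, including equality, is meant for a set of $n$ in the ultrafilter. A quantity is \emph{fixed} if it does not depend on $n$. Thus a bounded sequence in a lattice is fixed. Implied constants are fixed.

Given $N\to\infty$, we write $N^{o(1)}$ for a quantity bounded by $N^\epsilon$ for each fixed $\epsilon>0$, and $N^{-\infty}$ for one bounded by $N^{-a}$ for each fixed $a$. Any sequence is either $N^{o(1)}$ or larger in modulus than a fixed positive power of $N$.

The next lemma is a soft form of the usual separation property of lattice points near a sphere, cf.\ \cite{Bo}.

\begin{lemma}\label{Lsph}
Let a lattice $\Lambda$ and a number $K$ be fixed, and let $\xi$, $E$ be sequences. Only finitely many fixed $p\in\Lambda$ satisfy $||\xi+p|^2-E|\le K$.
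\end{lemma}

\begin{proof}
Translating $\xi$, assume that $0$ is a solution. Every solution then has $|2\xi\cdot p+|p|^2|\le2K$. Apply this to finitely many solutions which span the space generated by all of them. It shows that the projection of $\xi$ onto that space has norm at most some fixed $C$. Thus every solution has $|p|^2\le2K+2C|p|$.
\end{proof}

\begin{remark}
In \cite{W} the centers lie in the annulus $||\xi|^2-E|\le\|V\|_\infty+1$. We can arrange this too, at the cost of a constant factor in \eqref{loc}, because points of $Z(\gamma,E,0)$ stay at bounded distance from that annulus. Suppose not, and for a sequence of counterexamples $\xi$ let $u_*(p)=\lim u(\xi+p)$. If $u_*(p)\ne0$, the maximizer $z$ of $|u(z)|e^{-(\gamma+1)|z-\xi-p|}$ is a peak with $z-\xi$ fixed. By Lemma \ref{Lsph} there are finitely many such $z$, so $u_*$ decays exponentially. But $(\|V\|_\infty+1)|u_*|\le|\hat V*u_*|$ pointwise. Plancherel's theorem gives $u_*=0$, although $u_*(0)=1$.
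\end{remark}

The property we shall prove by induction is the following. We call $H$ \emph{sparse} if for every integer $\gamma\ge1$ and every rational $\omega>0$ there is an integer $A$ such that, for every real $E$,
\begin{equation}\label{sparse}
\#\bigl\{\xi\in\Gamma:\ \xi\in Z(\gamma,E',(2+|\xi|)^{-A})\text{ for some }E'\in E+\omega\Z\bigr\}\le A.
\end{equation}

\section{Resonant layers and reduction to finite rank}

In this section $H$ and an integer $\gamma\ge1$ are fixed, $N\to\infty$ is a sequence of integers, and
\[
\xi\in Z(\gamma,E,N^{-\infty}),\qquad U=U(\xi,N):=\spn\{q\in Q:\ |\xi\cdot q|\le N^{o(1)}\}.
\]
Then $U$ is fixed and $|\pi\xi|\le N^{o(1)}$. For some fixed $c\in(0,1]$ we have $|\xi\cdot q|\ge N^{2c}$ for all $q\in Q\setminus U$. We allow $U$ to be the whole space. We \emph{assume that $H^U$ is sparse}.

Put $\zeta=\pi^\perp\xi$. Fix a rational $\omega>0$ such that $|\pi^\perp\eta|^2\in\omega\Z$ for all $\eta\in\Gamma$. Let $A$ be the constant in \eqref{sparse} for $H^U$, $\gamma+2$ and $\omega$. Let $F$ be the set of sequences $y\in\Gamma^U$ such that
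\[
|y|\le N^{o(1)},\qquad y\in Z^U(\gamma+2,E',N^{-\kappa})\quad\text{for some $E'\in E+\omega\Z$ and some fixed $\kappa>0$.}
\]
For such $y$ we have $N^{-\kappa}\le(2+|y|)^{-A}$. Hence $\#F\le A$. Lemma \ref{Lred} with $L=1$ shows that $\pi\xi\in F$.

For fixed $p\in\pi^\perp\Gamma$, the \emph{layer} $p$ is $\{\eta\in\Gamma:\pi^\perp\eta=\zeta+p\}$. We identify it with a subset of $\Gamma^U$ through $\pi$, and set
\[
e_p=E-|\zeta+p|^2\in E+\omega\Z.
\]
The layer is \emph{resonant} if $|e_p-|y|^2|\le C_{\gamma+2}$ for some $y\in F$. By Lemma \ref{Lsph} there are finitely many resonant layers. Let $r$ be $A$ times their number. Note that $U$, $F$ and $r$ do not change if $N$ is replaced by $N'$ with $\log N'\asymp\log N$.

\begin{lemma}\label{Lcount}
Consider a fixed number of unit vectors $\psi_i\in\ell^2(\Gamma^U)$, supported in $|y|\le N^{o(1)}$, with
\[
\|(H^U-E_i')\psi_i\|\le N^{-\kappa},\qquad E_i'\in E+\omega\Z,
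\]
where $\kappa>0$ is fixed. Suppose that $\langle\psi_i,\psi_j\rangle\to0$ whenever $i\ne j$ and $E_i'=E_j'$. Then each $E_i'$ is within $C_{\gamma+2}$ of some $|y|^2$ with $y\in F$, and at most $A$ of the $E_i'$ coincide. In particular there are at most $A':=A^2\lceil1+2C_{\gamma+2}/\omega\rceil$ vectors.
\end{lemma}

\begin{proof}
Let $\psi$ be a unit linear combination of vectors with the same energy $E'$. Then $\|(H^U-E')\psi\|=O(N^{-\kappa})$ and $1/\|\psi\|_\infty\le N^{o(1)}$. So a point where $|\psi|$ is largest is a peak for $E'$ and belongs to $F$. The first claim follows from \eqref{shell}. If $A+1$ energies coincided, we could choose $\psi$ vanishing on $F$, which is impossible.
\end{proof}

A witness may grow exponentially. We show next that it nevertheless yields a quasimode on boundedly many layers.

\begin{lemma}\label{Lquasi}
For each fixed $a$ and all sufficiently large fixed $B$ there is $\tilde u\ne0$, supported where $|\pi^\perp(\eta-\xi)|\le B$ and $|\eta-\xi|\le\log^2N$, with $\|(H-E)\tilde u\|\le N^{-a}\|\tilde u\|$. In particular $E$ is within $N^{-\infty}$ of the spectrum of $H$.
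\end{lemma}

\begin{proof}
Let $u$ be the witness of $\xi$. Put $\kappa=c/(4b)$, and introduce the norm $\sigma(\eta)=|\eta|+\kappa|\pi^\perp\eta|\log N$. We claim that there is a fixed $C$ such that every sequence $\eta$ with $\sigma(\eta-\xi)=O(\log N)$ satisfies
\begin{equation}\label{decay}
|u(\eta)|\le N^Ce^{-\sigma(\eta-\xi)}.
\end{equation}
We may assume that $|u(\eta)|$ exceeds a fixed negative power of $N$. Let $z$ maximize $|u(z)|e^{-\gamma|z-\eta|-\sigma(z-\eta)}$. Then $|u(z)|\ge|u(\eta)|$ and
\begin{equation}\label{maxi}
|u(\eta)|\le e^{\gamma|z-\xi|-\gamma|z-\eta|-\sigma(z-\eta)}\le e^{\gamma|\eta-\xi|-\sigma(z-\eta)}.
\end{equation}
So $\sigma(z-\xi)=O(\log N)$, and $z$ lies in a fixed layer $p$. By maximality, Lemma \ref{Lred} applies to $u/u(z)$ with $\gamma+1$ in place of $\gamma$, $L=N^\kappa$, $\delta=N^{-\infty}$ and $X\ge N^c$. It gives $\pi z\in Z^U(\gamma+2,e_p,N^{-c/4})$. Thus $\pi z\in F$ and $p$ is resonant.

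This leaves finitely many possible sequences $z$. Therefore $\sigma(z-\xi)\le C'\log N$ with $C'$ independent of $\eta$, and the first inequality in \eqref{maxi} yields \eqref{decay} with $C=(\gamma+1)C'$.

Let $\tilde u$ be the restriction of $u$ to $\sigma(\eta-\xi)\le B\kappa\log N$. Then $\|\tilde u\|\ge1$. By \eqref{peak}, and by \eqref{decay} applied to the largest boundary term,
\[
\|(H-E)\tilde u\|\le N^{C+1-\kappa(B-b)}.\qedhere
\]
\end{proof}

Given a fixed integer $B$, choose an integer $T\le N^{o(1)}$ larger than $|\pi\xi|+\log^2N$ and larger than each of those $|e_p|$, $|p|\le B$, which are $N^{o(1)}$. For $|p|\le B$, then, either $|e_p|\le T$ or $|e_p|$ exceeds a fixed positive power of $N$. Set
\begin{equation}\label{box}
\Omega=\{\eta\in\Gamma:\ |\pi\eta|\le T,\ |\pi^\perp\eta-\zeta|\le B\}.
\end{equation}
Split $t=(t',t'')$, where $t'$ collects the amplitudes with $q_i\in U$. Let $H_\Omega(w)$ be obtained from $H_\Omega$ by replacing $t''$ with a complex vector $w$.

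A point $z\in\Omega$ with $|z|^2=E+O(1)$ lies in a layer with $|e_p|\le T^2+O(1)$. Hence $|e_p|\le T$ and $|\pi z|^2\le T+O(1)$. By \eqref{agmon}, if $w$ is real and bounded and $\phi$ is a unit eigenvector of $H_\Omega(w)$ with eigenvalue $E+O(1)$, then
\begin{equation}\label{edge}
|\phi(\eta)|\le N^{-\infty}\qquad\text{for }|\pi\eta|\ge T/2.
\end{equation}

\begin{proposition}\label{Pcluster}
Let $\epsilon=c/5$. There is a disc $\mathcal D\subset\{|\mu-E|\le N^{-\epsilon}\}$, with center and radius in $N^{-1}\Z$, such that the following hold.

{\rm(i)} For all complex $|w|\le N^\epsilon$, $H_\Omega(w)$ has no eigenvalue on $\partial\mathcal D$, and the multiset $\Sigma(w)$ of its eigenvalues in $\mathcal D$ has at most $r$ elements.

{\rm(ii)} If $a\ge1$ is fixed and $B$ is large enough, $\Sigma(t'')$ contains a point within $N^{-a}$ of $E$.
\end{proposition}

It will be essential that $r$ and $\epsilon$ do not depend on $a$ or $B$.

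\begin{proof}
The operator $H_\Omega(0)$ is a direct sum over layers. By \eqref{edge}, Lemma \ref{Lcount} applies, with $E'=e_p$, to its eigenvectors on the layer $p$ whose eigenvalues are within $N^{-\epsilon}$ of $E$. They occur only on resonant layers, at most $A$ on each, so there are at most $r$ in all. We can therefore choose $\mathcal D$ with center within $1/N$ of $E$ and radius between $N^{-\epsilon}/4$ and $N^{-\epsilon}/2$, so that $R_0=(H_\Omega(0)-\mu)^{-1}$ has norm at most $N^{2\epsilon}$ for $\mu\in\partial\mathcal D$.

The perturbation $W=H_\Omega(w)-H_\Omega(0)$ only joins layers $p$ and $p+\pi^\perp q$ with $q\in Q\setminus U$. Their values of $e_p$ differ by $2\zeta\cdot q+O(1)$, which is at least $N^{2c}$ in modulus. On one of the two layers, therefore, $R_0$ has norm at most $N^{-c}$. It follows that $\|(R_0W)^2\|=O(N^{4\epsilon-c})\to0$. So $1+R_0W$ is invertible, and the number of eigenvalues in $\mathcal D$ does not depend on $w$. This proves (i). Part (ii) follows from Lemma \ref{Lquasi}.
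\end{proof}

\section{Single mode perturbations and generic $V$}

We keep the setting of sect.~3 and assume also that $|\xi|\le N$. Fix $q\in Q\setminus U$. For fixed $s\in(0,1]$, let $w_s$ give amplitude $s$ to $\pm q$ and amplitude $0$ to the other frequencies outside $U$. Let $Y$ be multiplication by $2q\cdot y$ on $\Gamma^U$. We write $\tilde O(h)$ for a quantity of norm at most $N^{o(1)}|h|$.

\begin{lemma}\label{Lmode}
Let $B$ be large enough and $\mu\in\Sigma(w_s)$. There are $X=2\zeta\cdot q+O(1)$, a number $\lambda\in\mu+\omega\Z$ with $|\lambda|\le N^{o(1)}$, and a unit vector $\psi\in\ell^2(\Gamma^U)$ supported in $|y|\le N^{o(1)}$, such that
\begin{equation}\label{eff}
\Bigl[H^U-\lambda+\frac{2s^2}{X^2}G-\frac{2s^2}{X^3}(GY+YG)\Bigr]\psi=\tilde O(X^{-4}),\qquad G=H^U-\lambda+|q|^2.
\end{equation}
\end{lemma}

\begin{proof}
Take an eigenvector $\phi$ and a layer $p$ on which it has the largest norm. Normalize that norm to be $1$. On any layer $p'$ with $|e_{p'}|>T$, the eigenvalue equation bounds the norm of $\phi$ by $O(1/|e_{p'}|)$. So $|e_p|\le T$, and $\phi$ has norm $O(N^{-c})$ on the layers $p\pm\pi^\perp q$. By \eqref{edge} and Lemma \ref{Lcount}, $p$ is resonant. The set of resonant layers does not depend on $B$, so for large $B$ we have $|p+l\pi^\perp q|\le B$ for $|l|\le4$.

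Let $se^{i\theta}$ be the coefficient of the frequency $q$. Extend $\phi$ by zero, and put
\[
\psi_l(y)=e^{-il\theta}\phi(\zeta+p+y+lq),\qquad X=2(\zeta+p)\cdot q,\qquad\lambda=\mu-|\zeta+p|^2.
\]
By \eqref{edge}, for $|l|\le4$,
\begin{equation}\label{chain}
(H^U-\lambda+l^2|q|^2+lY+lX)\psi_l+s(\psi_{l-1}+\psi_{l+1})=O(N^{-\infty}).
\end{equation}
On the supports involved, $H^U-\lambda$ and $Y$ have norm $N^{o(1)}$, while $N^c\le|X|\le CN$. So $\psi_l=O(|X|^{-1})$ for $1\le|l|\le4$, and then $\psi_l=O(X^{-2})$ for $|l|=2,3$. Substituting repeatedly in \eqref{chain} gives
\begin{align*}
\psi_{\pm2}&=\frac{s^2}{2X^2}\psi_0+\tilde O(X^{-3}),\\
\psi_{\pm1}&=\Bigl[\mp\frac sX+\frac s{X^2}(G\pm Y)\mp\frac s{X^3}(G\pm Y)^2\mp\frac{s^3}{2X^3}\Bigr]\psi_0+\tilde O(X^{-4}).
\end{align*}
The equation for $l=0$ is now \eqref{eff} with $\psi=\psi_0$.
\end{proof}

\begin{lemma}\label{Lorth}
Let $\mu_*$ be within a fixed negative power of $N$ of $E+\omega\Z$. Consider a fixed number of solutions $(\lambda_i,s_i,X_i,\psi_i)$ of \eqref{eff}, with the same $q$, with $|\lambda_i|$ and the supports of the unit vectors $\psi_i$ bounded as in Lemma \ref{Lmode}, and with
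\[
N^c\le X_i\le CN,\qquad\dist(\lambda_i,\mu_*+\omega\Z)\le N^{-5}.
\]
Suppose that either

{\rm(i)} the $s_i$ are equal and $|X_i-X_j|\ge1$ for $i\ne j$, or

{\rm(ii)} the $s_i$ are distinct and $X_i-X_j=O(1)$.

\noindent Then there are at most $A'$ solutions.
\end{lemma}

\begin{proof}
A change of $\lambda_i$ by $N^{-5}$ is absorbed by the error in \eqref{eff}, so assume $\lambda_i\in\mu_*+\omega\Z$. We have $(H^U-\lambda_i)\psi_i=\tilde O(X_i^{-2})$. By Lemma \ref{Lcount} it suffices to show that $\langle\psi_i,\psi_j\rangle\to0$ when $\lambda_i=\lambda_j$ and $i\neq j$.

Say $X=X_i\le X_j$. The operators in \eqref{eff} are symmetric. Pairing each equation with the other vector and subtracting, we get
\[
\alpha\langle G\psi_i,\psi_j\rangle=\beta\langle(GY+YG)\psi_i,\psi_j\rangle+\tilde O(X^{-4}),
\]
where $\alpha=s_i^2X_i^{-2}-s_j^2X_j^{-2}$ and $\beta=s_i^2X_i^{-3}-s_j^2X_j^{-3}$. In both cases $X^{-3}=O(|\alpha|)$ and $\beta=O(|\alpha|/X)$. Hence $\langle G\psi_i,\psi_j\rangle=\tilde O(X^{-1})$. Since $G\psi_i=|q|^2\psi_i+\tilde O(X^{-2})$, the claim follows.
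\end{proof}

To pass from the special amplitudes $w_s$ to almost all amplitudes, we use the following version of Cartan's estimate.

\begin{lemma}\label{Lcartan}
Let $K,R\ge1$, $a>6K$ and $N\ge N_0(K,R)$. Let $f$ be holomorphic with $|f|\le1$ on $\{w\in\C^l:|w|\le N^{1/K}\}$. If $|f(w_0)|\ge N^{-K}$ for some real $w_0$ with $|w_0|\le1$, then
\[
\mes\{w\in\R^l:\ |w|\le R,\ |f(w)|\le N^{-a}\}\le C(l,K,R)\,N^{-(a-6K)/(3K^2)}.
\]
\end{lemma}

\begin{proof}
Let $\rho=N^{1/(3K)}$, and let $g(\tau)=f(w_0+\tau\vartheta)$ for a real unit vector $\vartheta$. By Jensen's formula on $|\tau|\le\rho^2$, $g$ has at most $3K^2$ zeros in $|\tau|\le\rho$. Write $g=Ph$, where $P$ is the monic polynomial with these zeros. The maximum principle on $|\tau|\le\rho^2$ gives $|h|\le1$, and $|h(0)|\ge N^{-2K}$. Harnack's inequality for $-\log|h|$ gives $|h|\ge N^{-6K}$ on $|\tau|\le\rho/2$. On that disc, $|g(\tau)|\le N^{-a}$ forces $\tau$ to be within $N^{-(a-6K)/(3K^2)}$ of a zero of $P$. Now integrate in polar coordinates about $w_0$.
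\end{proof}

We can now state the genericity condition. It does not refer to sequences. Take a $Q$-subspace $U\not\supset Q$, a rational $\omega>0$, and integers $K,N\geq 1$. A \emph{block} is a pair $(\Omega,\mathcal D)$ of the following kind. The set $\Omega$ is as in \eqref{box}, with $\zeta\in\pi^\perp\Gamma$, $|\zeta|\le N$, and integers $0\le T,B\le N$. The disc $\mathcal D$ has center and radius in $N^{-1}\Z\cap[-N^3,N^3]$, and $\partial\mathcal D$ misses the spectrum of $H_\Omega(w)$ for all complex $|w|\le N^{1/K}$. Each block has its multiset $\Sigma(w)$ of eigenvalues in $\mathcal D$. Let $\mathcal F(U,\omega,K,N)$ consist of the functions
\begin{equation}\label{res}
\prod_{\mu\in\Sigma(w)}(\mu-e-h),\qquad\prod_{\mu\in\Sigma(w),\ \mu'\in\Sigma'(w)}(\mu-\mu'-h).
\end{equation}
Here $\Sigma,\Sigma'$ come from blocks, $h\in\omega\Z\cap[-N^3,N^3]$, and $e\le N^3$ is an eigenvalue of $H^{U'}$ for a $Q$-subspace $U'\subset U$. These functions are symmetric in the eigenvalues of each block, hence holomorphic in $w$.

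\begin{proposition}\label{Pgen}
There are exponents $a(K)\ge1$ such that almost every $t$ has the following property. For all $U,\omega,K$ and all large $N$, if $f\in\mathcal F(U,\omega,K,N)$ satisfies $|f|\le1$ on $|w|\le N^{1/K}$ and $|f(t'')|\le N^{-a(K)}$, then $|f|<N^{-K}$ on the real unit ball.
\end{proposition}

\begin{proof}
The family depends on $t'$ but not on $t''$. For large $N$ it has at most $N^C$ members, with $C$ depending only on the dimension. Choose $a(K)=6K+3K^2(C+2)$. For each $t'$, Lemma \ref{Lcartan} and the Borel--Cantelli lemma give the assertion for almost every $t''$. Being a block is an open condition on $t'$, and the functions \eqref{res} vary continuously with $t'$. So the exceptional set is Borel and Fubini's theorem applies.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{proposition}\label{Pmain}
If $Q$ spans the ambient space, then $H$ is sparse for almost every $t$.
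\end{proposition}

\begin{proof}
We use induction on the dimension, the case of dimension $0$ being trivial. For almost every $t$, all $H^U$ with $U$ a proper $Q$-subspace are sparse, and Proposition \ref{Pgen} holds. Fix such a $t$. Suppose that for some $\gamma,\omega$ the inequality \eqref{sparse} fails for every $A=n$, at an energy $E$ depending on $n$. Dividing $\omega$ by an integer, we may assume that $|\pi_U^\perp\eta|^2\in\omega\Z$ for all $U$ and $\eta$.

The sets in \eqref{sparse} have more than $n$ points. By a greedy choice we obtain infinitely many sequences $\xi_1,\xi_2,\dots$ with
\[
|\xi_j|\to\infty,\qquad|\xi_i-\xi_j|\to\infty\ \ (i\ne j),\qquad\xi_j\in Z(\gamma,E_j,|\xi_j|^{-\infty}),\qquad E_j\in E+\omega\Z.
\]
Passing to an infinite subfamily, assume that $U(\xi_j,|\xi_j|)=U$ for all $j$. This subspace is proper because $|\pi\xi_j|\le|\xi_j|^{o(1)}$. So sects.~3 and 4 apply to $\xi_j$, for any integer $N\ge|\xi_j|$ with $\log N\asymp\log|\xi_j|$. We write $\zeta_j,r_j,\epsilon_j,\Sigma_j$ for the resulting objects. The number $A'$ is the same for all $j$.

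\smallskip
\noindent\emph{Case 1: two of the scales are far apart, say $\log|\xi_1|=o(\log|\xi_2|)$.}
Let $U'$ be spanned by the $q\in Q$ for which $|\xi_2\cdot q|$ is at most a fixed power of $|\xi_1|$. Then $U'\subset U$. Put $y=\pi_{U'}\xi_2$ and $N=\lceil|\xi_1|+|y|\rceil$, so that $\log N\asymp\log|\xi_1|$. Lemma \ref{Lred} gives
\[
y\in Z^{U'}(\gamma+1,E',N^{-\infty}),\qquad E'\in E+\omega\Z.
\]
The operators attached to the $Q$-subspaces of $U'$, including $U'$ itself, are sparse. Lemma \ref{Lquasi}, applied to $H^{U'}$ and $y$, therefore gives an eigenvalue $e$ of $H^{U'}$ with $|e-E'|\le N^{-\infty}$. Let $h=E_1-E'\in\omega\Z$. By \eqref{shell}, $e$ and $h$ are $O(N^2)$.

Choose first an integer $K\ge\max(1/\epsilon_1,5r_1)$, and then $B$ large. By Proposition \ref{Pcluster}, the function
\[
f(w)=\prod_{\mu\in\Sigma_1(w)}(\mu-e-h)
\]
belongs to $\mathcal F(U,\omega,K,N)$, is bounded by $1$, and has $|f(t'')|\le N^{-a(K)}$. Take $q\in Q\setminus U$ with $\zeta_1\cdot q>0$. By Proposition \ref{Pgen}, $|f(w_s)|<N^{-K}$ for every $s\in(0,1]$. So $\Sigma_1(w_s)$ contains a point within $N^{-5}$ of $\mu_*=e+h$. Applying Lemma \ref{Lmode} for $A'+1$ different values of $s$ contradicts Lemma \ref{Lorth}(ii).

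\smallskip
\noindent\emph{Case 2: $\log|\xi_i|\asymp\log|\xi_j|$ for all $i,j$.}
The finite set $F$ is now the same for all $j$ and contains every $\pi\xi_j$. We may thus assume that all $\pi\xi_j$ are equal, so that $|\zeta_i-\zeta_j|\to\infty$ for $i\neq j$.

For each $q\in Q\setminus U$, the relation $q\cdot(\zeta_i-\zeta_j)=O(1)$ is an equivalence relation on the indices. Since $Q$ spans, no two distinct indices are equivalent for all $q$. So some $q$ has infinitely many classes. After thinning the family again, and possibly changing the sign of $q$, we have
\[
q\cdot\zeta_j>0,\qquad|q\cdot(\zeta_i-\zeta_j)|\to\infty\quad(i\ne j).
\]

Keep the indices $j\le J=r_1A'+2$, and let $N=\lceil\max_{j\le J}|\xi_j|\rceil$. Choose an integer $K\ge\max_{j\le J}\max(1/\epsilon_j,5r_1r_j)$, and then $B$ large. For $2\le j\le J$ the function
\[
f_j(w)=\prod_{\mu\in\Sigma_1(w),\ \mu'\in\Sigma_j(w)}(\mu-\mu'-E_1+E_j)
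\]
satisfies the hypotheses of Proposition \ref{Pgen}, again by Proposition \ref{Pcluster}. Hence $|f_j(w_1)|<N^{-K}$. So some $\mu\in\Sigma_1(w_1)$ and $\mu'\in\Sigma_j(w_1)$ are congruent modulo $\omega$ up to $N^{-5}$. As $\#\Sigma_1(w_1)\le r_1$, the same $\mu=\mu_*$ occurs for $A'+1$ indices $j$. Applying Lemma \ref{Lmode} to the corresponding $\mu'$ contradicts Lemma \ref{Lorth}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Gamma=\Z^d$ and $U=\spn Q$. By Proposition \ref{Pmain}, $H^U$ is sparse for almost every $t$. If $\xi\in Z(\gamma,E,0)$, Lemma \ref{Lred} gives $\pi\xi\in Z^U(\gamma+1,E-|\pi^\perp\xi|^2,0)$. By \eqref{sparse}, $\pi\xi$ takes a bounded number of values. For each of them, \eqref{shell} confines $|\pi^\perp\xi|^2$ to an interval of length $2C_\gamma$. If $\dim U^\perp\le1$, this leaves a bounded number of points $\xi$, and Lemma \ref{Lpeak} applies.

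Suppose that $\dim U^\perp\ge2$. The ground state $\phi_0$, with eigenvalue $E_0$, is invariant under translations by $U^\perp$. Hence $e^{i\zeta\cdot x}\phi_0$ is an eigenfunction with eigenvalue $E_0+|\zeta|^2$ for each $\zeta\in\Z^d\cap U^\perp$. A circle about $0$ in a rational plane which contains one rational point contains infinitely many. Clearing denominators gives arbitrarily many $\zeta$ of the same length. So the multiplicities are unbounded, and therefore so are the $L^\infty$ norms.
\end{proof}

\begin{proof}[Proof of the Corollary]
By compactness of the witnesses, the condition $\xi\in Z(\gamma,E,0)$ is closed in $(V,E)$. So the hypothesis of Lemma \ref{Lpeak} defines a Borel set of polynomials. It has full measure by the preceding proof and integration over the phases.

Simplicity follows from a standard argument. For $s>0$ the periodic eigenvalues $\lambda_l(s)$ of $-\partial^2+2s\cos x$ are simple \cite{In}, hence analytic in $s$. Their differences are nonconstant, since $\lambda_l(s)+2s\sim(2l+1)\sqrt s$ as $s\to\infty$. So some $V_*=\sum_{i\le d}2s_i\cos x_i$ has simple spectrum. Along any line through $V_*$ the eigenvalues form analytic branches \cite{Ka}. These are distinct at $V_*$, so they meet at only countably many points of the line. Integrate in polar coordinates about $V_*$.
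\end{proof}

\section{Convexity and proof of Theorem \ref{T2}}

Here $\Gamma=\Z^2$, $v_q=\hat V(q)$ and $Q=\operatorname{supp}\hat V\ne\emptyset$. The set $Q$ lies on $\nu\le2k^2+2k$ lines through the origin. Put
\[
X(\xi)=\min_{q\in Q}|\xi\cdot q|,\qquad a_p(\xi)=2\xi\cdot p+|p|^2,\qquad\Phi(\xi)=\sum_{q\in Q}\frac{|v_q|^2|q|^2}{4(\xi\cdot q)^2}\asymp X(\xi)^{-2}.
\]
Constants may depend on $V$ and $\gamma$.

\begin{lemma}\label{Lasym}
Let $\xi\in Z(\gamma,E,0)$, with $X=X(\xi)$ large and $a_p(\xi)\ne0$ for $0<|p|_\infty\le3k$. Then $E=|\xi|^2+\Phi(\xi)+O(X^{-4})$.
\end{lemma}

\begin{proof}
Let $\mathcal L=-2i\xi\cdot\nabla-\Delta$, so that $\mathcal Le^{ip\cdot x}=a_pe^{ip\cdot x}$. For $\psi=e^{i\xi\cdot x+S}$ we have
\[
H\psi=(|\xi|^2+\mathcal LS-\nabla S\cdot\nabla S+V)\psi.
\]
On polynomials of degree at most $3k$, let $\mathcal L^{-1}$ remove the mean and divide the other coefficients by $a_p$. Take $S=S_1+S_2+S_3$, where
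\[
S_1=-\mathcal L^{-1}V,\qquad S_2=\mathcal L^{-1}(\nabla S_1\cdot\nabla S_1),\qquad S_3=2\mathcal L^{-1}(\nabla S_1\cdot\nabla S_2).
\]
We have $|a_q|\ge X$ for $q\in Q$, and the other divisors are nonzero integers. So $S_j=O(X^{-j})$, and
\[
\mathcal LS-\nabla S\cdot\nabla S+V=-\int\nabla S_1\cdot\nabla S_1-2\int\nabla S_1\cdot\nabla S_2+O(X^{-4}),
\]
the error being a polynomial of degree at most $6k$. The second integral involves only the coefficients of $S_2$ at frequencies in $Q$. These are $O(X^{-3})$, so the integral is $O(X^{-4})$. The first term equals
\[
\sum_{q\in Q}\frac{|v_q|^2|q|^2}{4(\xi\cdot q)^2-|q|^4}=\Phi(\xi)+O(X^{-4}).
\]
Thus $(H-|\xi|^2-\Phi(\xi))\psi=O(X^{-4})$ and $\psi=e^{i\xi\cdot x}+O(X^{-1})$ in the norm $\sum_\eta|\hat f(\eta)|e^{\gamma|\eta-\xi|}$. Pairing with the witness $u$ of $\xi$ gives
\[
(E-|\xi|^2-\Phi(\xi))\langle u,\hat\psi\rangle=O(X^{-4}),\qquad\langle u,\hat\psi\rangle=1+O(X^{-1}).\qedhere
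\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\gamma$ and a large $X_0$. By \eqref{shell} we need only count $Z(\gamma,E,0)$ for large $E$. For such $E$, a given line contains at most two lattice points of the annulus \eqref{shell}. There are three kinds of peaks.

(1) Those with $X(\xi)<X_0$. They lie on finitely many lines independent of $E$, so their number is bounded.

(2) Those with $a_p(\xi)=0$ for some $0<|p|_\infty\le3k$. There are at most $2((6k+1)^2-1)=72k^2+24k$ of these.

(3) The others. We show that there are at most $8\nu$. By Lemma \ref{Lasym} they all lie on the circle $|\xi|^2=R:=\lfloor E\rfloor$, and with $e=E-R>0$ they satisfy
\begin{equation}\label{level}
|\Phi(\xi)-e|\le Ce^2\le e/2.
\end{equation}
Differentiating twice with respect to arc length on this circle,
\[
\bigl((\xi\cdot q)^{-2}\bigr)''=\frac{6|q|^2}{(\xi\cdot q)^4}-\frac4{R(\xi\cdot q)^2}\ge\frac{2|q|^2}{(\xi\cdot q)^4}.
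\]
Hence $\Phi''\ge c\Phi^2$ on each of the $2\nu$ arcs between the poles of $\Phi$. By convexity, \eqref{level} defines at most two intervals in each arc. On such an interval $\Phi''\ge ce^2/4$, while $\Phi$ oscillates by at most $2Ce^2$. So its length is bounded. A lattice triangle with bounded sides has bounded circumradius, so for large $R$ the interval contains at most two lattice points. This gives the bound $8\nu$.

By Lemma \ref{Lpeak}, $V$ is localizing.

For the multiplicity, take $\gamma=1$ and suppose that a sequence of eigenvalues $E\to\infty$ has multiplicity greater than $12\nu+72k^2+24k$. A peak of the first kind lies on a line $\zeta+U$, where $U$ is one of the $\nu$ directions, $\zeta\in\pi^\perp\Z^2$ and $|\zeta|^2=E+O(1)$. There are at most $2\nu$ such lines. The lattice points of each project onto a fixed coset of $\Z^2\cap U$. On that coset consider the bounded solutions of $H^U\psi=\lambda\psi$, where $\lambda=\lim(E-|\zeta|^2)$. They decay rapidly and are the Fourier coefficients of solutions of a second order ordinary differential equation. So they form a space of dimension at most two.

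We can therefore choose an eigenvector $u$ with $\|u\|_\infty=1$ which vanishes at the peaks of kinds (2) and (3), and whose restriction to each of these lines is orthogonal to the corresponding space. The maximum of $|u|$ is attained at a peak, necessarily of kind (1). By Lemma \ref{Lred}, the restriction of $u$ to its line converges pointwise to a nonzero bounded solution. This solution is orthogonal to itself, a contradiction. Finally, $12\nu+72k^2+24k\le144k^2$.
\end{proof}

\section{Smooth potentials and proof of Theorem \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}(a)]
Restrict $(t_1,t_2)$ to a square centered at $0$, and choose $C_0\ge2\|\hat V\|_{\ell^1}+2$ throughout it. Let $u=\hat\phi$ have a large eigenvalue $E$. Put $N=\lceil\sqrt E\rceil$ and $\mathcal A=\{\xi\in\Z^2:||\xi|^2-E|\le C_0\}$. Then
\begin{equation}\label{off}
|u(\eta)|\le C_0^{-1}\sum_q|\hat V(q)|\,|u(\eta-q)|,\qquad\eta\notin\mathcal A,
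\end{equation}
so $\|u\|_{\ell^1}\le2\sum_{\mathcal A}|u|$. Call $\xi\in\mathcal A$ \emph{heavy} if $|u(\xi)|\ge N^{-2}$. It suffices to bound the number of heavy points. Exchanging the coordinates if necessary, we count those $\xi=(\xi_1,\xi_2)$ with $|\xi_1|\le|\xi_2|$. We fix $t_2$ and write $t=t_1$, $H=H(t)$.

Three lattice points on a circle of radius comparable to $N$ have diameter at least $cN^{1/3}$ \cite{Ja}. So a disc of radius $N^{1/4}$ contains at most $r$ points of $\mathcal A$, with $r$ independent of $E$. In particular, boundedly many of our points have $|\xi_1|$ in a given interval of length $N^{1/5}$. Also, boundedly many have $|\xi_1|\le N^{1/2}$, since $\xi_2$ then takes boundedly many values. It remains to show that, for almost every $t$ and large $N$, there are no two heavy points with
\begin{equation}\label{pair}
N^{1/2}\le|\xi_1|\le|\xi_1'|-N^{1/5}.
\end{equation}

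Let $\Omega$ be the disc of radius $T=N^{1/100}$ about a heavy point $\xi$ with $|\xi_1|\ge N^{1/2}$. Between the radii $T/4$ and $T/2$ there is a ring of width comparable to $T$ which misses $\mathcal A$. There \eqref{off} gives $|u(\eta)|\le\frac12\max_{|z-\eta|\le\sqrt T}|u(z)|+O(N^{-\infty})$. By iteration, $u=O(N^{-\infty})$ on the middle half of the ring. Cutting $u$ off at the middle of the ring and normalizing gives a quasimode for $E$ with error $O(N^{-\infty})$.

Put $X=2\xi_1$, $P=-i\partial_1-\xi_1$, $g=-2tX^{-1}\sin x_1$ and $\tau=\partial_1g$. Then
\[
e^{-ig}H(t)e^{ig}=H(0)+2t^2X^{-2}+G,\qquad G=\tau P+P\tau+2t^2X^{-2}\cos2x_1.
\]
Let $h(t)=(H(0)+G)_\Omega$. Multiplying the quasimode by $e^{-ig}$ moves only $O(N^{-\infty})$ of it outside $\Omega$. So at the actual value of $t$, $h(t)$ has an eigenvalue $E-2t^2X^{-2}+O(N^{-\infty})$.

Now let $t$ be complex with $|t|\le|X|$. Write $G_\Omega=\sum_{1\le|l|\le2}G_l$, where $G_l$ shifts frequencies by $(l,0)$ and $\|G_l\|\le CT|t/X|$. The matrix $J=\sum G_l/(lX)$ commutes with $\partial_2^2$ and satisfies $[XP,J]=G_\Omega$. Denoting by $V_\Omega$ the potential part of $h(0)$, we get
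\begin{equation}\label{sim}
(1+J)h(t)-h(0)(1+J)=[J,P^2+V_\Omega]+JG_\Omega=O(T^3|t|X^{-2}).
\end{equation}
Since $\|J\|=o(1)$, each eigenvalue of $h(t)$ is within $O(T^3|t|X^{-2})=o(1)$ of one of $h(0)$.

A nonzero vector $\psi$ vanishing on $\mathcal A$ has $\|(h(0)-E)\psi\|>\|\psi\|$. So $h(0)$ has at most $r$ eigenvalues within $1$ of $E$. Take a disc centered at a point of $N^{-1}\Z$ nearest to $E$, with radius in $N^{-1}\Z\cap[1/8,1/4]$, whose boundary is at distance at least $c(r)>0$ from the spectrum of $h(0)$. Let $\Sigma(t)$ be the multiset of eigenvalues of $h(t)$ in this disc. It has at most $r$ elements.

For a pair as in \eqref{pair}, set $\alpha=2X^{-2}-2X'^{-2}\ge N^{1/5}|X|^{-3}$ and
\[
f(t)=\prod_{\mu\in\Sigma(t),\ \mu'\in\Sigma'(t)}(\mu-\mu'+\alpha t^2).
\]
This function is holomorphic and bounded by $1$ for $|t|\le|X|/2$. It is $O(N^{-\infty})$ at the actual value of $t$. Let $t_*=|X|N^{-1/10}$. As $t$ runs over $[0,t_*]$, $\alpha t^2$ covers $[0,1/|X|]$, whereas the error in \eqref{sim} is $o(1/|X|)$. So at some point of $[0,t_*]$ every factor has modulus at least $c/|X|$, and there $|f|\ge N^{-2r^2}$.

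Lemma \ref{Lcartan} now applies to $w\mapsto f(t_*w)$ with $K=2r^2+20$. For each $N$ there are only polynomially many such functions, since $f$ is determined by $\xi$, $\xi'$ and the two discs. By Borel--Cantelli there is $a$ such that, for almost every $t$ and all large $N$, all of them exceed $N^{-a}$ in modulus at $t$. This excludes \eqref{pair}, and Fubini's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
Let $\mathcal G_K$ be the set of $V\in\mathcal X$ having an orthonormal eigenbasis bounded by $K$. It is closed, by continuity of the eigenvalues and compactness of the eigenfunctions with a given index. By Baire's theorem it suffices to show that its interior $\mathcal O$ is empty. Suppose not.

\smallskip
\noindent\emph{Step 1. For $V\in\mathcal O$, every eigenspace satisfies $\sum_j|\phi_j(x)|^2\le K^2$.}
Take $x$ where the sum is nonzero, and a trigonometric polynomial $W$ approximating the point mass at $x$. The compression of $W$ to the eigenspace is nearly of rank one. Its top eigenvalue is simple, with eigenvector close to the normalization of $\sum_j\overline{\phi_j(x)}\phi_j$. By first order perturbation theory, this eigenvector is a limit of eigenfunctions of $-\Delta+V+\tau W$, $\tau\to0$, with simple eigenvalues. These are bounded by $K$, and the claim follows. In particular all multiplicities are at most $K^2$, and all eigenfunctions are bounded by $K$.

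\smallskip
\noindent\emph{Step 2. A group of $2M$ adjustable eigenvalues.}
Take a trigonometric polynomial $V_0\in\mathcal O$, ignoring its mean, and an integer $M>16K^4$. On a circle with enough lattice points choose greedily $p_1,\dots,p_M$, none parallel to a frequency of $V_0$, such that the sums $\sum\varepsilon_ip_i$ with $\varepsilon_i\in\{0,\pm1\}$ are distinct. Let $H_s$ have the potential
\[
V_s=V_0+\sum_i2s_i\cos(p_i\cdot x).
\]
Let $\mu(\tau)$ and $g_\tau>0$ be the ground state energy and normalized ground state of $-|p_1|^2\partial_y^2+2\tau\cos y$ on $\T$. Fix a small $s_0>0$ and put $\bar s=(s_0,\dots,s_0)$. Then $V_{\bar s}\in\mathcal O$, $-1<\mu(s_0)<0$, $\mu'(s_0)<0$ and $\int g_{s_0}\ge1/2$. Avoiding countably many $s_0$, we also arrange that $\mu(s_0)+\mathbb Q$ misses the spectrum of $H^U$ for each line $U$ spanned by a frequency of $V_0$. With $p_i^\perp$ the rotation of $p_i$ by a right angle, put
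\[
R=n^2|p_1|^2,\qquad E=R+\mu(s_0),\qquad f_i^\pm=e^{\pm inp_i^\perp\cdot x}g_{s_0}(p_i\cdot x).
\]

We claim that if $n\to\infty$, $s\to\bar s$, $\|\phi\|=1$ and $\|(H_s-E)\phi\|\to0$, then
\begin{equation}\label{span}
\dist(\phi,\spn\{f_i^\pm\})\to0.
\end{equation}
Let $L$ be large, and define $X(\xi)$ as in sect.~6 from the frequencies of $V_s$. On the set $||\xi|^2-E|\ge L$, $\hat\phi$ has norm $O(1/L)$. A point outside this set with $X(\xi)\ge2L$ has all its neighbors $\xi-q$ inside it. Since $E$ stays away from $\Z$, the equation shows that $\hat\phi$ has norm $O(1/L)+o(1)$ on such points as well.

What remains are segments of length $O(L)$ in lines $\zeta+U$, where $U$ is a direction of $V_s$ and $|\zeta|^2=R+O(1)$. There are at most two such lines for each $U$. Letting $L\to\infty$, we see that the restrictions of $\hat\phi$ to these lines carry all the mass in the limit. They converge in $\ell^2$ to solutions of $H^U\psi=(\mu(s_0)+R-|\zeta|^2)\psi$. For directions of $V_0$ these solutions vanish, by the choice of $s_0$. For $U=\R p_i$ we must have $\zeta=\pm np_i^\perp$, and for small $s_0$ the ground state is the only eigenvector of $H^U$ with negative energy. This proves \eqref{span}.

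Conversely, let $S=O(1/n)$ be the polynomial of mean zero solving $\pm2inp_i^\perp\cdot\nabla S=V_s-2s_i\cos(p_i\cdot x)$. The $2M$ functions $(1+S)e^{\pm inp_i^\perp\cdot x}g_{s_i}(p_i\cdot x)$ are asymptotically orthonormal quasimodes, with energies $R+\mu(s_i)$ and errors $O(1/n)$. Together with \eqref{span} this shows the following. There is $\delta>0$ such that, for $s$ in a small ball about $\bar s$ and $n$ large, $H_s$ has exactly $2M$ eigenvalues within $\delta$ of $E$, and they equal $R+\mu(s_i)+o(1)$ uniformly.

\smallskip
\noindent\emph{Step 3. An eigenfunction spread over many directions.}
Let $\lambda(s)$ be the least of these eigenvalues. On the hyperplane $\sum s_i=Ms_0$, the function $\min_i\mu(s_i)$ has a strict local maximum at $\bar s$. So $\lambda$ has a local maximum on this hyperplane at a point $s^*$ with $s^*\to\bar s$.

By first order perturbation theory, no combination $\sum c_i\cos(p_i\cdot x)$ with $\sum c_i=0$ is positive definite on the eigenspace of $\lambda(s^*)$. By separation of convex sets, there are real orthonormal eigenfunctions $\phi_\alpha$ in this eigenspace, and weights $\varrho_\alpha\ge0$ of sum $1$, such that
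\[
\sum_\alpha\varrho_\alpha\int2\cos(p_i\cdot x)\,\phi_\alpha^2\quad\text{does not depend on }i.
\]
By \eqref{span}, $\phi_\alpha=\sum_i(c_{\alpha i}f_i^++\overline{c_{\alpha i}}f_i^-)+o(1)$ in $L^2$, with $2\sum_i|c_{\alpha i}|^2\to1$. The integral above equals $2\mu'(s_0)|c_{\alpha i}|^2+o(1)$. Hence $2\sum_\alpha\varrho_\alpha|c_{\alpha i}|^2\to1/M$ for each $i$.

By Step 1 some $\varrho_\alpha$ is at least $K^{-2}$. For this $\alpha$ we have $|c_{\alpha i}|\le K/\sqrt M$ for all $i$ and large $n$, and so $\sum_i|c_{\alpha i}|\ge\sqrt M/(2K)-o(1)$. The Riesz product
\[
\Pi=\prod_i\bigl(1+\cos(np_i^\perp\cdot x+\arg c_{\alpha i})\bigr)
\]
is nonnegative, has integral $1$, and is bounded independently of $n$. Therefore
\[
K\ge\int\phi_\alpha\Pi=\Bigl(\int g_{s_0}\Bigr)\sum_i|c_{\alpha i}|+o(1)\ge\frac{\sqrt M}{4K}-o(1).
\]
This contradicts $M>16K^4$.
\end{proof}

\end{document}
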